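\documentclass{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\cl}{cl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Smoothness of multivalued optimal transport\\ between convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For arbitrary smooth positive densities on two positively curved convex hypersurfaces, we show that both maps carrying the optimal plan for the cost $\frac{|x-y|^2}{2}$ are smooth away from the free boundaries of the regions where mass splits or merges. No mass splits on the free boundary. The main step is a Liouville theorem for a nonconcave combination of three Monge--Amp\`ere operators.
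\end{abstract}

\section{Introduction}
Our aim is to prove the two theorems below. Throughout, $n\ge2$, $0<\alpha<1$, and $\X,\Y$ are $C^\infty$ boundaries of convex bodies in $\R^{n+1}$ with positive principal curvatures. The basic example is $\X=\Y=\Sn$. By a theorem of Gangbo and McCann, the optimal plan for the cost $\frac{|x-y|^2}{2}$ between positive continuous densities on $\X$ and $\Y$ is carried by two graphs. One is that of a homeomorphism $t^+:\X\to\Y$. The other is that of an injective map $t^-$, defined on the set $S\subset\X$ of points that have a second optimal destination. We call $S$ the \emph{splitting set}; precise definitions are in Section~\ref{sec:setup}.

\begin{thm}\label{thm:main}
Let $\mu=\rho\,dVol$ and $\nu=\bar\rho\,dVol$ be probability measures on $\X$ and $\Y$ with positive $C^{k,\alpha}$ densities, $k\ge0$, and let $\gamma$ be the optimal plan. Then $S$ is compact, the set
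\[
\Sigma:=\partial S\cup(t^+)^{-1}\big(t^-(\partial S)\big)
\]
is compact and nowhere dense, and the following hold.
\begin{enumerate}[(i)]
\item The map $t^+$ on $\X\setminus\Sigma$ and the map $t^-$ on $\Int S$ are $C^{k+1,\alpha}_{loc}$ diffeomorphisms onto their images.
\item No mass splits on $\partial S$. More precisely,
\[
\gamma=(Id\times t^+)_\#\big((\rho-m)\,dVol\big)+(Id\times t^-)_\#(m\,dVol),
\]
where $m\ge0$ vanishes outside $\Int S$ and is $C^{k,\alpha}_{loc}$ in $\Int S$.
\end{enumerate}
If the densities are $C^\infty$, so are $t^+$, $t^-$ and $m$ on these open sets. They are real analytic there if the hypersurfaces and densities are.
\end{thm}

\begin{thm}\label{thm:liouville}
Let $K,\bar K$ be positive definite matrices and let $a,\bar a,b,\bar b>0$. Suppose $U\in C^{1,1}_{loc}(\R^n)$ is convex and satisfies, almost everywhere,
\begin{equation}\label{model}
\begin{gathered}
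a\det(D^2U+K)+\bar b\det D^2U-\bar a\det(I+\bar KD^2U)=b,\\
a\det(D^2U+K)\le b .
\end{gathered}
\end{equation}
Then $U$ is a quadratic polynomial.
\end{thm}

The free boundary has to be excluded in Theorem~\ref{thm:main}, and smoothness of the densities puts no restriction on its local shape.

\begin{prop}\label{prop:sharp}
Let $\X=\Y=\Sn$.
\begin{enumerate}[(i)]
\item If $\rho$ and $\bar\rho$ are proportional to $e^{\kappa x_{n+1}}$ and $e^{-\kappa y_{n+1}}$ with $\kappa$ large, then $t^+$ fails to be differentiable along an $(n-1)$-sphere.
\item There is an open geodesic ball $B$ such that every compact $Z\subset B$ equals $S\cap B$ for some pair of smooth positive densities, with $m>0$ on $\Int Z$.
\end{enumerate}
\end{prop}

Gangbo and McCann \cite{GM00} proved that $t^\pm$ are continuous. On the sphere, McCann and Sosio \cite{MS11} proved local H\"older continuity away from the points where the normals at $x$ and $t^+(x)$ are orthogonal. Kitagawa and Warren \cite{KW12} obtained smoothness on the sphere under smallness conditions that prevent splitting, and Jeong and Kitagawa \cite{JK23} obtained single valued continuous maps between nearby measures on general $C^1$ convex boundaries. Theorem~\ref{thm:main} has no smallness condition, and its main content concerns the region where mass does split. The theory of Ma, Trudinger and Wang \cite{MTW05} does not apply there, because each branch transports an unknown portion of the mass, which is a priori only measurable.

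The idea of the proof is as follows. A point $x\in S$ supplies $t^+(x)$ and $t^-(x)$, and $t^-(x)$ is also supplied by $(t^+)^{-1}(t^-(x))$. These three points are determined by $x$ and the gradient of the potential at $x$. Eliminating the unknown mass therefore gives a local equation, which becomes \eqref{model} when its coefficients are frozen. The inequality in \eqref{model} says that $t^-$ carries nonnegative mass. The equation is elliptic, but in general its level set is not convex (Remark~\ref{rmk:nonconcave}). So the Evans--Krylov theorem is unavailable, and nonconcave equations can have $C^{1,1}$ solutions that are not $C^2$ \cite{NV07}. We show that an exponential of the Jacobian $a\det(D^2U+K)$ is nevertheless a strict subsolution of the linearized equation. Since we can only compute this at smooth points, we maximize the Jacobian over the smooth points of all nonquadratic entire solutions. Savin's small perturbation theorem \cite{Sav07} and the unique continuation theorem of Armstrong and Silvestre \cite{AS11} then give Theorem~\ref{thm:liouville}. An improvement of flatness for the pair of potentials transfers the result to the hypersurfaces, and also shows that almost every point where mass splits is interior to $S$.

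Our third derivative calculation is in the tradition of Calabi \cite{Cal58}. Estimates for other nonconcave equations appear in \cite{CY00,SW16,Col16,Pin16}; in particular, Collins \cite{Col16} also applies the linearized operator to a function of one summand of the equation. The flatness argument adapts the scheme of \cite{Sav07}. Near $\partial S$ the potentials solve a two membranes problem for two different operators, in the sense of \cite{CDS17}. We do not address whether $\partial S$ is regular under additional nondegeneracy assumptions.

The paper is organized as follows. Section~\ref{sec:setup} recalls the structure of the optimal plan. Section~\ref{sec:jacobi} contains the subsolution calculation. In Section~\ref{sec:stay} we show that coupled points never have orthogonal normals, and in Section~\ref{sec:equation} we derive the equation on $S$. Section~\ref{sec:flat} treats flat points, and Section~\ref{sec:proofs} completes the proofs.

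\medskip
\noindent\textbf{Notation:} The letters $c,C$ denote positive constants that may change from line to line, and $B_r=B_r(0)\subset\R^n$. Recurring symbols are listed below.

\medskip
\noindent\begin{tabular}{lll}
Notation & Definition & Location\\ \hline
$N$, $\II$ & outer unit normal, second fundamental form ($\II>0$) & \\
$\pi_x$ & orthogonal projection onto $T_x\X$ & \\
$Jt$ & absolute Jacobian determinant of a map $t$ & \\
$\sigma(x,y)$ & $\ip{N(x)}{N(y)}$ & \\
$G$, $\Gamma$ & $u(x)+v(y)-\ip xy$ and its zero set & Theorem~\ref{thm:GM}\\
$Y^\pm(x,p)$ & the two branches of $(\pi_x|_\Y)^{-1}$ & Section~\ref{sec:setup}\\
$s^\pm$, $T$ & $(t^\pm)^{-1}$, $t^-(S)$ & Section~\ref{sec:setup}\\
$P,\bar P,M,F$ & operators associated with \eqref{model} & \eqref{operators}\\
$\A$ & the Hessians allowed by \eqref{model} & Section~\ref{sec:jacobi}\\
$\mathcal M^+$ & Pucci's maximal operator & \cite{CC95}
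\end{tabular}

\section{Set up of the problem}\label{sec:setup}
\subsection{The Kantorovich problem on convex hypersurfaces}
A plan is optimal if it minimizes $\int\frac{|x-y|^2}{2}\,d\gamma$, or equivalently maximizes $\int\ip xy\,d\gamma$, among measures on $\X\times\Y$ with marginals $\mu$ and $\nu$. We use the following result of \cite{GM00}, which is also summarized in \cite[Sections 2 and 4.1]{MS11}.

\begin{thm}[Gangbo--McCann]\label{thm:GM}
If $\rho,\bar\rho$ are bounded away from zero and infinity, the optimal plan $\gamma$ is unique. There are $u\in C^1(\X)$ and $v\in C^1(\Y)$ such that
\[
G(x,y):=u(x)+v(y)-\ip xy\ge0,\qquad \spt\gamma\subset\Gamma:=\{G=0\}.
\]
The set $\Gamma\cap\{\sigma\ge0\}$ lies in $\spt\gamma$ and is the graph of a homeomorphism $t^+:\X\to\Y$.
\end{thm}

We call $x$ and $y$ \emph{partners} if $(x,y)\in\Gamma$. Every point has a partner, so $u(x)=\max_y(\ip xy-v(y))$ is semiconvex, and so is $v$. Partners satisfy $\nabla u(x)=\pi_xy$. In particular $\gamma$ determines $u$ and $v$ up to additive constants.

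If $p$ is interior to the convex set $\pi_x(\Y)$, exactly two points $Y^\pm(x,p)\in\Y$ project to $p$. They satisfy $\pm\sigma(x,Y^\pm)>0$ and depend smoothly on $(x,p)$. If $p$ is a boundary point, only one point projects to it, and there $\sigma=0$. The same holds with $\X$ and $\Y$ exchanged. Hence
\[
\Gamma^-:=\Gamma\cap\{\sigma<0\}
\]
is the graph of a bijection $t^-$ from a set $S\subset\X$ to a set $T\subset\Y$, and $t^\pm(x)=Y^\pm(x,\nabla u(x))$ on $S$. We write $s^\pm:=(t^\pm)^{-1}$ and $\gamma^-:=\gamma|_{\Gamma^-}$. Since $\gamma-\gamma^-$ lives on the graph of $t^+$, every Borel set $E\subset\X$ satisfies
\begin{equation}\label{mass}
\mu(E)-\nu(t^+(E))=\gamma^-(E\times\Y)-\gamma^-(\X\times t^+(E)).
\end{equation}
Each statement below has a counterpart with $\X$ and $\Y$ exchanged, which we use without further comment. The next lemma is a quantitative form of \cite[Lemma 2.5]{GM00}.

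\begin{lemma}\label{lem:sole}
Let $x_0\in S$, and write $t^+(x_0)-t^-(x_0)=\lambda N(x_0)$ with $\lambda>0$. Then $G(x,t^+(x_0))\ge c\lambda|x-x_0|^2$ for all $x\in\X$, and $t^+(x_0)\notin\cl T$.
\end{lemma}
\begin{proof}
By uniform convexity,
\[
G(x,t^+(x_0))=G(x,t^-(x_0))+\lambda\ip{x_0-x}{N(x_0)}\ge c\lambda|x-x_0|^2 .
\]
So $x_0$ is the only partner of $t^+(x_0)$, and this pair has $\sigma>0$. By compactness, every point of $\cl T$ has a partner with $\sigma\le0$.
\end{proof}

\subsection{The Jacobian of $t^+$}
By Aleksandrov's theorem, $\nabla u$ is differentiable almost everywhere. At such a point $x$, if $\sigma(x,t^+(x))>0$, the map $t^+$ is differentiable. Differentiating $\nabla u=\pi_xt^+$ gives
\begin{equation}\label{jacobian}
W:=\nabla^2u+\ip{N(x)}{t^+(x)}\II\ge0,\qquad \det W=\sigma(x,t^+(x))\,Jt^+(x).
\end{equation}
Here $W$ is the Hessian of $G(\cdot,t^+(x))$ at its minimum point $x$. We also need a viscosity form of the upper bound on the Jacobian.

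\begin{lemma}\label{lem:viscosity}
Let $y_0=t^+(x_0)\notin\cl T$ and $\sigma(x_0,y_0)>0$. Suppose a smooth function $\phi$ touches $u$ from below at $x_0$, and $W:=\nabla^2\phi(x_0)+\ip{N(x_0)}{y_0}\II>0$. Then $\bar\rho(y_0)\det W\le\sigma(x_0,y_0)\rho(x_0)$.
\end{lemma}
\begin{proof}
After subtracting a small quadratic we may assume the touching is strict. The map $\tau(x):=Y^+(x,\nabla\phi(x))$ is a diffeomorphism near $x_0$, with Jacobian $\det W/\sigma(x_0,y_0)$ at $x_0$. Since $W>0$, there is a small closed coordinate ball $B$ around $x_0$ such that, for $x_1$ near $x_0$, the function $\ip{\cdot}{\tau(x_1)}-\phi$ is concave on $B$ and maximal at $x_1$.

Let $E:=\{x\in B: u<\phi+h\}$, which shrinks to $x_0$ as $h\downarrow0$. For $x_1\in E$, the function $\ip{\cdot}{\tau(x_1)}-u$ is larger at $x_1$ than anywhere on $B\setminus E$. It therefore has a critical point $x_2\in E$, and $\tau(x_1)=Y^+(x_2,\nabla u(x_2))=t^+(x_2)$. By \eqref{mass}, $\nu(\tau(E))\le\nu(t^+(E))\le\mu(E)$ for small $h$. Divide by the volume of $E$ and let $h\to0$.
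\end{proof}

\section{Calculation of the Jacobi inequality}\label{sec:jacobi}
This section concerns the constant coefficient equation \eqref{model}. For positive definite matrices $A$ and $B$ put
\begin{equation}\label{operators}
\begin{gathered}
P(A):=a\det(A+K),\qquad \bar P(B):=\bar a\det(B+\bar K),\\
M(A):=\big(\bar b-\bar P(A^{-1})\big)\det A,\qquad F(A):=P(A)+M(A)-b .
\end{gathered}
\end{equation}
A matrix $A\ge0$ satisfying the two conditions in \eqref{model} has $\bar b\det A\ge\bar a$, so it is invertible. Thus \eqref{model} says that $D^2U$ belongs to
\[
\A:=\{A>0: F(A)=0,\ P(A)\le b\}.
\]
On $\A$ we have $P(A)\le b$ and $\bar P(A^{-1})\le\bar b$. These bound $A$ and $A^{-1}$, so $\A$ is compact. Exchanging barred and unbarred parameters turns $F$ into
\begin{equation}\label{dual}
\bar F(B)=-F(B^{-1})\det B .
\end{equation}

Under a linear change of variables $A\mapsto\Lambda^TA\Lambda$, the functions $P$ and $M$ keep their form, with $K,\bar K$ replaced by $\Lambda^TK\Lambda$, $\Lambda^{-1}\bar K\Lambda^{-T}$ and with new positive constants. So we may do pointwise calculations at $A=I$. Set
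\begin{gather*}
R:=(I+K)^{-1},\qquad \bar R:=(I+\bar K)^{-1},\qquad E:=I-\bar R,\\
p:=P(I),\qquad q:=\bar P(I),\qquad m:=M(I).
\end{gather*}
The matrices $R,\bar R,E$ lie strictly between $0$ and $I$; we do not assume that $R$ and $\bar R$ commute. For symmetric $H$,
\begin{equation}\label{expansion}
\begin{aligned}
P(I+H)&=p\det(I+RH),\\
M(I+H)&=(m+q)\det(I+H)-q\det(I+EH).
\end{aligned}
\end{equation}
In particular $P'(I)=pR$ and $M'(I)=mI+q\bar R$.

\begin{lemma}\label{lem:elliptic}
There is a compact convex neighborhood $\mathcal K$ of $\A$, consisting of positive definite matrices, on which $F'$ is positive definite.
\end{lemma}
\begin{proof}
The second derivative of $\log\bar P(A^{-1})$ at $A=I$ in the direction $H$ is $\tr H^2-\tr(EHEH)\ge0$. Hence $\{A>0:M(A)\ge0\}$ is convex. It contains $\A$, and on it $F'>0$ by the formulas above. Let $\mathcal K$ be a small closed neighborhood of the convex hull of $\A$.
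\end{proof}

\begin{prop}\label{prop:jacobi}
There are $c,L>0$, depending only on $n$ and the parameters in \eqref{model}, with the following property. If $U$ is smooth on an open set and $D^2U\in\A$ there, then
\[
F^{kl}(D^2U)\,\partial_{kl}\,e^{LP(D^2U)}\ge c\,|D^3U|^2 .
\]
\end{prop}
\begin{proof}
Superscripts denote derivatives in the matrix entries, and $P$ stands for $P(D^2U)$. Fix a point and normalize so that $D^2U=I$ there. Since $\A$ is compact, this affects only the constants. Note that $m\ge0$. Put $H_k:=\partial_kD^2U$. Differentiating the equation twice gives $F^{kl}U_{klij}=-F''[H_i,H_j]$, so
\begin{align}
F^{kl}\partial_{kl}P&=F^{kl}P''[H_k,H_l]-P^{kl}F''[H_k,H_l]\notag\\
&=M^{kl}P''[H_k,H_l]-P^{kl}M''[H_k,H_l].\label{commutator}
\end{align}
Define vectors $r,t,e$ by $r_k=\tr(RH_k)$, $t_k=\tr H_k$, $e_k=\tr(EH_k)$. By \eqref{expansion},
\begin{align*}
P''[H_k,H_l]&=p\big(r_kr_l-\tr(RH_kRH_l)\big),\\
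M''[H_k,H_l]&=(m+q)\big(t_kt_l-\tr(H_kH_l)\big)-q\big(e_ke_l-\tr(EH_kEH_l)\big).
\end{align*}
For symmetric matrices $Z_1,Z_2,Z_3$ let
\[
\{Z_1,Z_2,Z_3\}:=\sum_{k,l}(Z_1)_{kl}\tr(Z_2H_kZ_3H_l)=\ip{(Z_1\otimes Z_2\otimes Z_3)D^3U}{D^3U}.
\]
Because $D^3U$ is a symmetric tensor, this trilinear form is symmetric in its arguments. If the $Z_i$ are positive definite, it is at least $|D^3U|^2$ times the product of their least eigenvalues. The right side of \eqref{commutator} equals $p(\mathcal I_1+\mathcal I_2)$, where
\begin{align*}
\mathcal I_1&=-\{mI+q\bar R,R,R\}+(m+q)\{R,I,I\}-q\{R,E,E\},\\
\mathcal I_2&=(mI+q\bar R)(r,r)-(m+q)R(t,t)+qR(e,e).
\end{align*}
Substituting $E=I-\bar R$ and using the symmetry of the form, we find
\[
\mathcal I_1=m\,\{R,\,I,\,I-R\}+q\,\{R,\,\bar R,\,2I-R-\bar R\}\ge c|D^3U|^2 .
\]
The once differentiated equation reads $(m+q)t=qe-pr$. Since $m\ge0$,
\[
(m+q)R(t,t)\le\frac1qR(qe-pr,qe-pr)\le qR(e,e)+C|r||D^3U| .
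\]
Thus $\mathcal I_2\ge-C|r||D^3U|$. As $\nabla P=pr$, we obtain
\[
F^{kl}\partial_{kl}P\ge c|D^3U|^2-C|\nabla P|^2 .
\]
Finally, $F^{kl}\partial_{kl}e^{LP}=Le^{LP}(F^{kl}\partial_{kl}P+LF^{kl}\partial_kP\,\partial_lP)$. By Lemma~\ref{lem:elliptic}, the claim follows for large $L$.
\end{proof}

\begin{rmk}\label{rmk:nonconcave}
In general the hypersurface $\A$ has principal curvatures of both signs. Take $n=3$, $I\in\A$, $p<q$, and diagonal $R,E$ with $I,R,E$ linearly independent. Choose a diagonal $H$ with $\tr H=0$ and $p\tr(RH)=q\tr(EH)\ne0$. It is tangent to $\A$, and
\begin{multline*}
F''[H,H]=p(1-p/q)(\tr RH)^2\\
-\big[p\tr(RHRH)+(m+q)\tr H^2-q\tr(EHEH)\big].
\end{multline*}
Repeating every diagonal entry $j$ times, with $p,q,m$ fixed, multiplies the first term by $j^2$ and the bracket by $j$. So $F''[H,H]>0$ in high dimensions. Nonzero matrices with zero diagonal are also tangent to $\A$, and for them $F''<0$.
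\end{rmk}

\section{Stay-away estimate}\label{sec:stay}
The cost degenerates where $\sigma=0$. The next result replaces the gradient estimates of \cite{KW12}. It uses only continuity and positivity of the densities.

\begin{prop}\label{prop:stay}
The function $\sigma$ does not vanish on $\Gamma$. Hence $|\sigma|\ge c$ on $\Gamma$, the sets $S$ and $T$ are compact, and $t^-:S\to T$ is a homeomorphism.
\end{prop}
\begin{proof}
For $\eps\ge0$ let $g_\eps(s):=\eps s^2+\eps^2s$.

\medskip\noindent\emph{Claim.} There is no sequence $(x_j,y_j,\eps_j)\to(x_*,y_*,0)$, with $(x_*,y_*)\in\Gamma$ and $\sigma(x_*,y_*)=0$, such that $(x_j,y_j)$ is a local minimum of $G-g_{\eps_j}(-\sigma)$ and
\[
\sigma(x_j,y_j)<0,\qquad t^+(x_j)\notin\cl T,\qquad s^+(y_j)\notin\cl S .
\]

Assume the Claim for now. Taking $\eps_j=0$ and using Lemma~\ref{lem:sole}, we see that $\sigma\le-2\delta$ on $\Gamma^-$ for some $\delta>0$. So $\Gamma^-$, $S$ and $T$ are compact. Suppose that $\Gamma_0:=\Gamma\cap\{\sigma=0\}$ is nonempty, and for small $\eps>0$ minimize $G-g_\eps(-\sigma)$ over $\{-\delta\le\sigma\le0\}$. On $\Gamma_0$ we have $G=0$, $\nabla G=0$ and $\nabla\sigma\neq0$, while $g_\eps'(0)>0$. Hence the minimum is negative. The function is nonnegative on $\{\sigma=0\}$, and also on $\{\sigma=-\delta\}$ for small $\eps$. So the minimum is interior. As $\eps\to0$, a subsequence of minimizers converges to some $(x_*,y_*)\in\Gamma_0$. The points $x_*,y_*$ each have only one partner, so $t^+(x_*)=y_*\notin T$ and $s^+(y_*)=x_*\notin S$. This contradicts the Claim.

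It remains to prove the Claim. Suppose such a sequence exists. We drop the index $j$ and write
\[
s:=-\sigma(x,y)>0,\qquad \ell:=s+\eps,\qquad g':=g_\eps'(s),\qquad\text{so that } s^2+g'=\ell^2 .
\]
Let $e:=N(y_*)\in T_{x_*}\X$ and $\bar e:=N(x_*)\in T_{y_*}\Y$, and put $\kappa:=\II(e,e)$, $\bar\kappa:=\II(\bar e,\bar e)$. We identify nearby tangent spaces by smooth orthonormal frames. Then $\nabla_x\sigma\to\II(e,\cdot)$.

\medskip\noindent\emph{First order conditions.} At the minimum, $\nabla u(x)=\pi_xy-g'\nabla_x\sigma$. So $y^+:=t^+(x)$ satisfies
\[
y^+-y=\lambda N(x)-g'\nabla_x\sigma
\]
for some $\lambda\in\R$, and $\lambda\to0$ by continuity of $t^+$. Both $y$ and $y^+$ lie on $\Y$. Taylor expansion of $\ip{y^+-y}{N(y)}$ and of $N(y^+)$ therefore gives
\begin{gather*}
\big(\tfrac12\bar\kappa+o(1)\big)\lambda^2=\lambda s+(\kappa+o(1))g',\\
0\le\sigma(x,y^+)=-s+(\bar\kappa+o(1))\lambda+O(g').
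\end{gather*}
Put $\beta:=(s^2+2\kappa\bar\kappa g')^{1/2}$, which is comparable to $\ell$. The first relation yields $\lambda=O(\ell)$ and $(\bar\kappa\lambda-s)^2=\beta^2+o(\ell^2)$. The second selects the positive root. Thus
\begin{equation}\label{firstorder}
\bar\kappa\lambda=s+\beta+o(\ell),\qquad\sigma(x,y^+)=\beta+o(\ell).
\end{equation}
In the same way, $x^+:=s^+(y)$ and the corresponding coefficient $\bar\lambda$ satisfy $\kappa\bar\lambda=s+\beta+o(\ell)$ and $\sigma(x^+,y)=\beta+o(\ell)$.

\medskip\noindent\emph{Second order conditions.} Let $\Psi:=\ip xy+g_\eps(-\sigma)$. The theorem on sums \cite[Theorem 3.2]{CIL92} gives matrices $H,\bar H$ in the closed second order subjets of $u$ at $x$ and of $v$ at $y$, with $H\oplus\bar H\ge\nabla^2\Psi-\ell^2I$. Put $W:=H+\ip{N(x)}{y^+}\II$ and $\bar W:=\bar H+\ip{N(y)}{x^+}\II$. The inequality becomes
\begin{equation}\label{block}
\begin{pmatrix}W-\Theta&-\Psi_{xy}\\-\Psi_{xy}^T&\bar W-\bar\Theta\end{pmatrix}\ge0,
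\end{equation}
where
\[
\Theta=\lambda\II+2\eps\nabla_x\sigma\otimes\nabla_x\sigma+O(\ell^2),\qquad
\bar\Theta=\bar\lambda\II+2\eps\nabla_y\sigma\otimes\nabla_y\sigma+O(\ell^2).
\]
By \eqref{firstorder}, $\Theta$ and $\bar\Theta$ lie between $c\ell I$ and $C\ell I$, and
\[
\omega:=\big(\Theta(e,e)\bar\Theta(\bar e,\bar e)\big)^{1/2}=s+\beta+2\eps\kappa\bar\kappa+o(\ell)\ge\beta+c\ell .
\]
Let $Z:=\omega^{-1}(\Theta e)\otimes(\bar\Theta\bar e)$, which has rank one and size $O(\ell)$. By the Cauchy--Schwarz inequality, the block matrix with diagonal blocks $\Theta,\bar\Theta$ and off-diagonal block $\mp Z$ is nonnegative. Adding it to \eqref{block} and taking a Schur complement, we get
\[
\det W\det\bar W\ge\det(\Psi_{xy}\pm Z)^2
\]
for both signs. Now $\Psi_{xy}$ converges to the Euclidean pairing of $T_{x_*}\X$ with $T_{y_*}\Y$. This pairing is the identity on $\{e,\bar e\}^\perp$ and annihilates $e$ and $\bar e$, so its cofactor matrix is $e\otimes\bar e$ up to sign. The two determinants $\det(\Psi_{xy}\pm Z)$ thus differ by $2\omega+o(\ell)$, and hence
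\[
\det W\det\bar W\ge(\omega+o(\ell))^2\ge\beta^2+c\ell^2 .
\]
On the other hand $W\ge\Theta>0$ and $\bar W\ge\bar\Theta>0$. Lemma~\ref{lem:viscosity} passes to closed subjets, since its hypotheses are open conditions. It gives
\[
\det W\det\bar W\le\sigma(x,y^+)\,\sigma(x^+,y)\,\frac{\rho(x)\bar\rho(y)}{\rho(x^+)\bar\rho(y^+)}=\beta^2+o(\ell^2),
\]
a contradiction.
\end{proof}

By invariance of domain, $t^-(\Int S)=\Int T$ and $t^-(\partial S)=\partial T$.

\section{The equation on the splitting set}\label{sec:equation}
We first bound the stretching of $t^+$ at points of $S$, by a volume comparison of the kind used in \cite{GM00,Loe09}.

\begin{lemma}\label{lem:lip}
We have $|t^+(x_1)-t^+(x_0)|\le C|x_1-x_0|$ for all $x_0\in S$ and $x_1\in\X$. The map $t^-:S\to T$ is bi-Lipschitz.
\end{lemma}
\begin{proof}
Let $y_i:=t^+(x_i)$, $r:=|x_1-x_0|$, $d:=|y_1-y_0|$ and $h:=\sqrt{rd}$. By uniform continuity we may assume that $0<r\le d$ and that $d$ is small. Consider the function
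\[
\Delta(x,y):=\ip{x-x_0}{y}-u(x)+u(x_0),
\]
which is affine in $y$. By Lemma~\ref{lem:sole} and Proposition~\ref{prop:stay}, $\Delta(x,y_0)\le-c|x-x_0|^2$. Also $\Delta(x,y_1)\le\Delta(x_1,y_1)\le\Delta(x_1,y_0)+rd\le h^2$.

Let $E$ be the set of points $y=Y^+(x_0,\pi_{x_0}((1-t)y_0+ty_1)+w)$ with $0\le t\le\frac12$, $w\in T_{x_0}\X$ and $|w|\le h$. Then $\nu(E)\ge c\,d\,h^{n-1}$. Such a point has the form $(1-t)y_0+ty_1+w+O(d)N(x_0)$. If $x$ is any partner of $y$, then $x$ maximizes $\Delta(\cdot,y)$, so
\[
0\le\Delta(x,y)\le-\tfrac c2|x-x_0|^2+h^2+h|x-x_0|+Cd|x-x_0|^2 .
\]
Thus $|x-x_0|\le Ch$, and $\nu(E)\le Ch^n$. It follows that $d\le Ch$, that is, $d\le Cr$. The last assertion follows from $t^-(x)=Y^-(x,\pi_xt^+(x))$ and its counterpart for $s^-$.
\end{proof}

Let $m\,dVol$ be the first marginal of $\gamma^-$. For $E\subset S$ the last term of \eqref{mass} vanishes, by Lemma~\ref{lem:sole}. We apply the area formula to $t^+$ on $S$, to $s^+$ on $T$, and to $t^-$. This gives, almost everywhere on $S$,
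\begin{equation}\label{balance}
m=\rho-\bar\rho(t^+)Jt^+=\big[\big(\bar\rho-\rho(s^+)Js^+\big)\circ t^-\big]\,Jt^-\ge0 .
\end{equation}
Call $x\in S$ \emph{good} if it is a density point of $S$, $\nabla u$ is differentiable at $x$, $\nabla v$ is differentiable at $t^-(x)$, and \eqref{balance} holds at $x$. Almost every point of $S$ is good.

Next we introduce coordinates. Fix $z=(x_0,y_0)\in\Gamma^-$ and a linear isomorphism $\Lambda:T_{x_0}\X\to\R^n$. For $x$ near $x_0$ and $y$ near $y_0$, set
\begin{gather*}
\xi:=\Lambda\pi_{x_0}(x-x_0),\qquad\eta:=\Lambda^{-T}\pi_{x_0}(y-y_0),\\
U(\xi):=G(x,y_0),\qquad V(\eta):=G(x_0,y).
\end{gather*}
Then
\begin{equation}\label{normalform}
G=U+V-\Phi,\qquad\Phi:=\ip{x-x_0}{y-y_0}=\xi\cdot\eta+\psi(\xi)\bar\psi(\eta),
\end{equation}
where $\psi=O(|\xi|^2)$ and $\bar\psi=O(|\eta|)$ are smooth. They are the components of $x-x_0$ and $y-y_0$ along $N(x_0)$.

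These choices determine the parameters in \eqref{operators}. Let $b,\bar b$ be the densities of $\mu,\nu$ with respect to $d\xi,d\eta$ at the origin. Write $t^+(x_0)=y_0+\lambda N(x_0)$, and let $K>0$ be the matrix of $\lambda\II(x_0)$ in the coordinates $\xi$. By \eqref{jacobian} and Lemma~\ref{lem:lip}, at points where $\nabla u$ is differentiable,
\begin{equation}\label{coordjac}
\begin{gathered}
\bar\rho(t^+)Jt^+\,dVol=\big(a+O(|\xi|^\alpha)\big)\det W\,d\xi,\\
0\le W=D^2U+K+O(|\xi|),
\end{gathered}
\end{equation}
for a constant $a>0$. Define $\bar K$ and $\bar a$ in the same way from $s^+$ and $V$. All parameters depend continuously on $(z,\Lambda)$.

Finally, put $U_r(\xi):=r^{-2}U(r\xi)$ and $V_r(\eta):=r^{-2}V(r\eta)$. Let $S_r$, $T_r$ and $t_r$ denote $S$, $T$ and $t^-$ in the rescaled coordinates.

\begin{lemma}\label{lem:rescaled}
On any fixed ball, the following hold for small $r$ with $\delta=Cr^\alpha$. The constants are locally uniform in $(z,\Lambda)$.
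\begin{enumerate}[(i)]
\item $U_r\ge0$ is uniformly semiconvex, $U_r(0)=0$, $|DU_r(\xi)|\le C|\xi|$, and $U_r(\xi)+V_r(\eta)\ge\xi\cdot\eta-\delta$. The map $t_r$ is uniformly bi-Lipschitz, and for $\xi\in S_r$,
\[
|t_r(\xi)-DU_r(\xi)|\le\delta,\qquad U_r(\xi)+V_r(t_r(\xi))\le\xi\cdot t_r(\xi)+\delta .
\]
\item Almost everywhere on $S_r$,
\[
C^{-1}I\le D^2U_r\le CI,\qquad|F(D^2U_r)|\le\delta,\qquad P(D^2U_r)\le b+\delta .
\]
\item Almost everywhere off $S_r$, for every matrix $A>0$,
\[
\tr\big((A+K)^{-1}(D^2U_r-A)\big)\ge\log\frac{b}{P(A)}-\delta .
\]
\end{enumerate}
The same statements hold for $V_r$, $T_r$ and $t_r^{-1}$, with $\bar F,\bar P,\bar K,\bar b$.
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{normalform}, Lemma~\ref{lem:lip}, and the identity $DU=\Phi_\xi(\xi,t^-(\xi))$ on $S$.

For (ii), let $\xi$ be a good point and put $\eta=t^-(\xi)$, $A=D^2U(\xi)$, $B=D^2V(\eta)$. Both matrices are bounded by Lemma~\ref{lem:lip}. Both are at least $-C|\xi|I$, because $G$ is minimal at $(\xi,\eta)$. Differentiating the identity above along $S$ gives $Dt^-=A+O(|\xi|)$, and likewise $Ds^-=B+O(|\xi|)$. Hence $BA=I+O(|\xi|)$. For small $\xi$ it follows that $C^{-1}I\le A\le CI$ and $B=A^{-1}+O(|\xi|)$. By \eqref{balance} and \eqref{coordjac}, the density of $m\,dVol$ with respect to $d\xi$ equals
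\begin{equation}\label{frozen}
b-P(A)+O(|\xi|^\alpha)=M(A)+O(|\xi|^\alpha)\ge0 .
\end{equation}

For (iii), let $x\notin S$ be a point where $\nabla u$ is differentiable. Small balls $E$ around $x$ miss $S$, so $\nu(t^+(E))\ge\mu(E)$ by \eqref{mass}. Hence $\bar\rho(t^+)Jt^+\ge\rho$ at $x$, and $a\det W\ge b-C|\xi|^\alpha$. Now use \eqref{coordjac} and the concavity inequality
\[
\log\det W\le\log\det(A+K)+\tr\big((A+K)^{-1}(W-A-K)\big).\qedhere
\]
\end{proof}

\section{Splitting near flat points}\label{sec:flat}
\begin{prop}\label{prop:flat}
Let $z_0=(x_0,y_0)\in\Gamma^-$ and $A_0\in\A$. Suppose that along some sequence $r\to0$,
\[
U_r\to\tfrac12A_0\xi\cdot\xi,\qquad V_r\to\tfrac12A_0^{-1}\eta\cdot\eta
\]
locally uniformly. Suppose also that either
\[
\textup{(a)}\ \ x_0\in\Int S\qquad\text{or}\qquad\textup{(b)}\ \ P(A_0)<b .
\]
Then $x_0\in\Int S$, and $u$ is $C^{2,\alpha}$ near $x_0$.
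\end{prop}

We keep these hypotheses throughout the section. They are symmetric in $\X$ and $\Y$: (a) gives $y_0\in\Int T$, and (b) gives $\bar P(A_0^{-1})<\bar b$. Replacing $\Lambda$ by $A_0^{1/2}\Lambda$, we assume $A_0=I$. For $z\in\Gamma^-$ near $z_0$ we choose $\Lambda$ continuously, and we add a subscript $z$ to the objects of Section~\ref{sec:equation}. Operators without a subscript refer to $z_0$.

\begin{defin}
Let $Q$ be a quadratic polynomial with $D^2Q>0$, $F_z(D^2Q)=0$ and $|DQ(0)|\le\frac12$, and let $Q^*$ be its Legendre transform. We say $(z,r)$ is $\eps$-flat with respect to $Q$ if
\[
U_{z,r}\le Q+\eps\quad\text{and}\quad V_{z,r}\le Q^*+\eps\quad\text{on }B_1 .
\]
\end{defin}

\begin{lemma}\label{lem:improve}
There are $\theta,\eps_0\in(0,1)$ and $C_0$ with the following property. Suppose $(z,r)$ is $\eps$-flat with respect to $Q$, and $|z-z_0|$, $|D^2Q-I|$, $\eps$ and $r^\alpha/\eps$ are all at most $\eps_0$. Then:
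\begin{enumerate}[(1)]
\item $|U_{z,r}-Q|\le2\eps$ on $B_{1/2}$;
\item $S_{z,r}$ meets $B_{1/4}(\xi)$ whenever $|\xi|\le\frac12$;
\item $(z,\theta r)$ is $\theta^\alpha\eps$-flat with respect to some $Q'$ with $|D^2Q'-D^2Q|\le C_0\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constants $\theta$ and $C_0$ are chosen in Step 5 and depend only on $F'(I)$ and $\alpha$. Take any sequence $(z_j,r_j,\eps_j,Q_j)$ of flat configurations along which the four quantities tend to zero. It suffices to prove (1)--(3) for large $j$ along a subsequence. Write $U_j,V_j,S_j,t_j,F_j,K_j$ for the corresponding objects, and $A_j:=D^2Q_j$. The errors $\delta_j$ in Lemma~\ref{lem:rescaled} are $o(\eps_j)$.

Since $Q_j^*(DQ_j(0))=-Q_j(0)$ and $V_j\ge0$, we have $Q_j(0)\le\eps_j$. Since $U_j\ge0$, we have $Q_j\ge-\eps_j$ on $B_1$. Hence $Q_j\to\frac12|\xi|^2$. Define on $B_1$
\[
f_j:=\frac{U_j-Q_j}{\eps_j}\le1,\qquad\bar f_j:=\frac{V_j-Q_j^*}{\eps_j}\le1 .
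\]
By Lemma~\ref{lem:rescaled}(i), on compact subsets of $B_1$,
\begin{equation}\label{lower}
f_j(\xi)+\bar f_j(DQ_j(\xi))\ge-o(1).
\end{equation}
So $f_j,\bar f_j\ge-1-o(1)$ locally, which proves (1). By semiconvexity, $DU_j$ converges locally uniformly to the identity. Using Lemma~\ref{lem:rescaled}(i) and $Q_j(\xi)+Q_j^*(\eta)\ge\xi\cdot\eta$, we get, on compact subsets of $B_1$,
\begin{equation}\label{upper}
t_j(\xi)=\xi+o(1)\quad\text{and}\quad f_j(\xi)+\bar f_j(t_j(\xi))\le o(1)\qquad\text{for }\xi\in S_j .
\end{equation}
Pass to a subsequence along which the suprema of $f_j$ and $\bar f_j$ over every rational ball in $B_1$ converge. Then the upper semicontinuous functions
\[
h(\xi):=\limsup_{j\to\infty,\ \xi'\to\xi}f_j(\xi'),\qquad\bar h(\xi):=\limsup_{j\to\infty,\ \xi'\to\xi}\bar f_j(\xi')
\]
do not change when we pass to further subsequences. They satisfy $|h|,|\bar h|\le1$, and $h+\bar h\ge0$ by \eqref{lower}.

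\medskip\noindent\emph{Step 1: both functions are almost subsolutions.} In case (a), $S_j\supset B_1$ for large $j$. In case (b), Lemma~\ref{lem:rescaled}(iii) applies with a positive right side. So in both cases
\begin{equation}\label{off}
\tr\big((A_j+K_j)^{-1}D^2f_j\big)\ge c/\eps_j\qquad\text{a.e.\ on }B_1\setminus S_j .
\end{equation}
Almost everywhere on $S_j\cap B_1$, Lemma~\ref{lem:rescaled}(ii) places $D^2U_j$ in the convex set $\mathcal K$ of Lemma~\ref{lem:elliptic}. This set contains $A_j$, and $F_j$ is uniformly elliptic on it. Moreover $F_j(D^2U_j)-F_j(A_j)\ge-\delta_j$. Therefore, with fixed ellipticity constants,
\begin{equation}\label{pucci}
\mathcal M^+(D^2f_j)\ge-o(1)\qquad\text{a.e.\ on }B_1 .
\end{equation}
Since $f_j$ is semiconvex, Jensen's lemma \cite[Lemma A.3]{CIL92} shows that \eqref{pucci} also holds in the viscosity sense. The same applies to $\bar f_j$.

\medskip\noindent\emph{Step 2: $S_j$ has positive density.} There is $c>0$ such that for every ball $B=B_s(\xi_0)\Subset B_1$,
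\begin{equation}\label{density}
|S_j\cap B|\ge cs^n\qquad\text{for large }j .
\end{equation}
To see this, take $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B':=B_{s/2}(\xi_0)$. The singular part of the distributional Hessian of $U_j$ is nonnegative. So \eqref{off} and Lemma~\ref{lem:rescaled}(ii) give
\[
o(1)=\int(U_j-Q_j)\tr\big((A_j+K_j)^{-1}D^2\zeta\big)\ge c|B'\setminus S_j|-C|B\cap S_j| .
\]
This proves \eqref{density}. Applying it to finitely many small balls proves (2).

\medskip\noindent\emph{Step 3: $h+\bar h=0$.} Fix $B_{4s}(\xi_0)\Subset B_1$. Let $H(s),\bar H(s)$ be the maxima of $h,\bar h$ on $\cl B_s(\xi_0)$, and let $\omega(s):=H(s)+\bar H(s)\ge0$. For $\tau>0$ and large $j$, the functions
\[
\phi_j:=H(4s)+\tau-f_j,\qquad\bar\phi_j:=\bar H(4s)+\tau-\bar f_j
\]
are nonnegative on $B_{4s}(\xi_0)$. By \eqref{upper}, $\phi_j+\bar\phi_j\circ t_j\ge\omega(4s)$ on $S_j\cap B_s(\xi_0)$. By \eqref{density} and the bi-Lipschitz bound on $t_j$, one of the two functions is at least $\omega(4s)/2$ on a subset of $B_{2s}(\xi_0)$ of measure $cs^n$. Along a subsequence it is always the same one.

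By Step 1 and the weak Harnack inequality \cite[Theorem 4.8]{CC95}, that function is at least $c\,\omega(4s)-o(1)$ on all of $B_{2s}(\xi_0)$. Letting $j\to\infty$ and then $\tau\to0$ gives $\omega(s)\le(1-c)\omega(4s)$. As $s\to0$, both $\omega(s)$ and $\omega(4s)$ tend to $h(\xi_0)+\bar h(\xi_0)$, which must therefore vanish. In particular $h=-\bar h$ is continuous.

\medskip\noindent\emph{Step 4: the linearized equation.} Let $\phi$ be smooth, and suppose $h-\phi$ has a strict local maximum at $\xi_0$. Then $f_j-\phi$ has local maxima converging to $\xi_0$. By Jensen's lemma there are points $\xi_j\to\xi_0$, avoiding any prescribed null sets, with
\[
D^2f_j(\xi_j)\le D^2\phi(\xi_0)+o(1).
\]
By \eqref{off}, $\xi_j\in S_j$ for large $j$. By \eqref{pucci}, the matrices $D^2f_j(\xi_j)$ are also bounded below. We may thus expand the inequality $F_j(A_j+\eps_jD^2f_j(\xi_j))\ge-\delta_j$ to first order, and we obtain $\tr(F'(I)D^2\phi(\xi_0))\ge0$.

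So $h$ is a viscosity subsolution of $\tr(F'(I)D^2h)=0$. By \eqref{dual} and $F(I)=0$ we have $\bar F'(I)=F'(I)$, so $\bar h=-h$ is a subsolution of the same equation. Hence $h$ is a smooth solution.

\medskip\noindent\emph{Step 5: the new polynomial.} Let $h_2$ be the second order Taylor polynomial of $h$ at $0$. Its coefficients are bounded by $C$, and $|h-h_2|\le C|\xi|^3$ on $B_{1/2}$, with $C$ depending only on $F'(I)$. Fix $\theta<\frac12$ with $C\theta^3\le\frac12\theta^{2+\alpha}$.

Since $\tr(F'(I)D^2h_2)=0$, there are $\tau_j=o(\eps_j)$ such that $\tilde Q_j:=Q_j+\eps_jh_2+\tau_j|\xi|^2$ satisfies $F_j(D^2\tilde Q_j)=0$. Its Legendre transform is $\tilde Q_j^*=Q_j^*-\eps_jh_2+o(\eps_j)$ on $B_1$. On $B_\theta$ we have $f_j\le h+o(1)$ and $\bar f_j\le-h+o(1)$. Hence, for large $j$,
\[
U_j\le\tilde Q_j+\theta^{2+\alpha}\eps_j,\qquad V_j\le\tilde Q_j^*+\theta^{2+\alpha}\eps_j\qquad\text{on }B_\theta .
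\]
As $D\tilde Q_j(0)\to0$, conclusion (3) holds with $Q'(\xi)=\theta^{-2}\tilde Q_j(\theta\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Choose $\eps\le\eps_0$ with $C_0\eps/(1-\theta^\alpha)\le\eps_0/2$. Then choose $r$ with $r^\alpha\le\eps_0\eps$ such that $(z_0,r)$ is $\frac\eps2$-flat with respect to $\frac12|\xi|^2$. For all $z\in\Gamma^-$ close enough to $z_0$, the pair $(z,r)$ is then $\eps$-flat with respect to a multiple of $|\xi|^2$ whose Hessian is within $\eps_0/2$ of $I$. Lemma~\ref{lem:improve} can be iterated, so $(z,\theta^ir)$ is $\theta^{i\alpha}\eps$-flat and satisfies (1) and (2) for every $i\ge0$.

Suppose there is a point $x'\notin S$ very close to $x_0$. Let $x$ be a nearest point of $S$ to $x'$, and let $z=(x,t^-(x))$. A geodesic ball in the complement of $S$ touches $x$. So for some $|\xi|=\frac12$ and all large $i$, the ball $B_{1/4}(\xi)$ misses $S_{z,\theta^ir}$. This contradicts (2), and hence $x_0\in\Int S$.

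By (1), on every small ball of radius $s$ centered near $x_0$ in a fixed chart, $u$ is within $Cs^{2+\alpha}$ of a quadratic polynomial. By Campanato's characterization of H\"older spaces, $u$ is $C^{2,\alpha}$ near $x_0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}
We use two published results on viscosity solutions of $\tilde F(D^2U)=0$. Here $\tilde F$ is uniformly elliptic, $Q$ is a quadratic polynomial solving the equation, and $\tilde F$ is smooth near $D^2Q$.
\begin{enumerate}
\item[(S)] If solutions $U_j$ converge to $Q$ uniformly on $B_{2r}$, then for large $j$ they are smooth on $B_r$, and they converge to $Q$ in $C^3(B_r)$. This is \cite[Theorem 1.3]{Sav07} combined with Schauder estimates.
\item[(UC)] A solution on $\R^n$ that equals $Q$ on a nonempty open set equals $Q$ everywhere \cite[Theorem 1]{AS11}.
\end{enumerate}
Note also that $F$ and $P$ are linear combinations of minors. By the weak continuity of minors, $F(D^2U)$ and $P(D^2U)$ converge weakly-$*$ along locally uniformly convergent sequences that are bounded in $C^{1,1}_{loc}$.

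\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Let $\mathcal K$ be as in Lemma~\ref{lem:elliptic}, and let $\mathcal M^+$ have the ellipticity constants of $F$ on $\mathcal K$. The operator
\[
\tilde F(H):=\min_{A\in\mathcal K}\big(F(A)+\mathcal M^+(H-A)\big)
\]
is uniformly elliptic, and it equals $F$ on $\mathcal K$ because $\mathcal K$ is convex. Every entire $C^{1,1}_{loc}$ function with $D^2U\in\A$ almost everywhere is a viscosity solution of $\tilde F(D^2U)=0$. Let $\mathcal C$ be the class of such functions with $U(0)=0$ and $DU(0)=0$. By compactness of $\A$ and weak continuity, $\mathcal C$ is compact under locally uniform convergence.

For $U\in\mathcal C$ define the regularity scale
\[
r_U(\xi):=\sup\{r>0: U\in C^3(B_r(\xi))\text{ and }|D^3U|\le1/r\text{ there}\},
\]
with $\sup\emptyset=0$. It is infinite exactly when $U$ is quadratic. It is positive almost everywhere, by (S) applied to blow-ups at points of second differentiability. If $r=r_U(\xi)\in(0,\infty)$, then $r^{-2}U(\xi+r\,\cdot)$, minus an affine function, belongs to
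\[
\mathcal C_1:=\{U\in\mathcal C:r_U(0)=1\}.
\]

Suppose $\mathcal C$ contains a nonquadratic function. Then $\mathcal C_1\neq\emptyset$, and we set
\[
P_{\max}:=\sup\{P(D^2U(0)):U\in\mathcal C_1\}.
\]
By the rescaling just described,
\begin{equation}\label{extremal}
P(D^2U(\xi))\le P_{\max}\quad\text{if }U\in\mathcal C\text{ is nonquadratic and }r_U(\xi)>0 .
\end{equation}
Take a maximizing sequence $U_j\in\mathcal C_1$ converging to some $U\in\mathcal C$. The limit is not quadratic, since otherwise (S) would give $r_{U_j}(0)\to\infty$. As $|D^3U_j|\le1$ on $B_1$, the convergence is in $C^2_{loc}(B_1)$ and $U\in C^{2,1}(B_1)$. So $U$ is smooth on $B_1$, and $P(D^2U(0))=P_{\max}$.

By \eqref{extremal}, $P(D^2U)$ attains its maximum over $B_1$ at the origin. By Proposition~\ref{prop:jacobi} and the strong maximum principle it is constant on $B_1$, and the same proposition then gives $D^3U=0$ on $B_1$. By (UC), $U$ is quadratic, a contradiction.
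\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:stay}, $S$ and $T$ are compact. So $\Sigma=\partial S\cup s^+(\partial T)$ is compact and nowhere dense. By Lemma~\ref{lem:sole}, $S$ and $s^+(T)$ are disjoint. Thus $\X\setminus\Sigma$ is the disjoint union of the open sets
\[
\Int S,\qquad s^+(\Int T),\qquad\mathcal O:=\X\setminus(S\cup s^+(T)).
\]

\medskip\noindent\emph{The set $\Int S$.} Let $x_0\in\Int S$ and $z_0=(x_0,t^-(x_0))$. As $r\to0$, the sets $S_r$ cover any fixed ball. By Lemmas~\ref{lem:lip} and~\ref{lem:rescaled}, the functions $U_r$ are bounded in $C^{1,1}_{loc}$. By Lemma~\ref{lem:rescaled}(ii) and weak continuity, a subsequence converges to a convex entire solution of \eqref{model}. By Theorem~\ref{thm:liouville}, the limit is $\frac12A_0\xi\cdot\xi$ with $A_0\in\A$. Lemma~\ref{lem:rescaled}(i) then gives $t_r(\xi)\to A_0\xi$ and $V_r(A_0\xi)\to\frac12A_0\xi\cdot\xi$ locally uniformly. So case (a) of Proposition~\ref{prop:flat} applies, and $u\in C^{2,\alpha}_{loc}(\Int S)$.

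The point $t'(x):=s^+(t^-(x))$ is the second intersection of $\X$ with the line through $x$ in the direction $N(t^-(x))$. Like $t^\pm(x)$, it is a smooth function of $(x,\nabla u(x))$. Equation \eqref{balance} now holds everywhere in $\Int S$ and reads
\[
\bar\rho(t^+)Jt^++\bar\rho(t^-)Jt^--\rho(t')Jt'=\rho .
\]
In the coordinates of Section~\ref{sec:equation} centered at a given point, this is $F(D^2U)=0$ at that point, with $D^2U\in\A$. So the three Jacobians are nonzero, and by Lemma~\ref{lem:elliptic} we have an elliptic equation for $u$. It is polynomial in $\nabla^2u$ and $C^{k,\alpha}$ in $(x,\nabla u)$. Schauder theory \cite[Lemma 17.16]{GT01} gives $u\in C^{k+2,\alpha}_{loc}(\Int S)$. Hence $t^\pm$ are $C^{k+1,\alpha}_{loc}$ diffeomorphisms there, and $m=\rho-\bar\rho(t^+)Jt^+$ is $C^{k,\alpha}_{loc}$.

\medskip\noindent\emph{The set $s^+(\Int T)$.} By symmetry, $s^+$ is a $C^{k+1,\alpha}_{loc}$ diffeomorphism on $\Int T$, and $t^+$ is its inverse.

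\medskip\noindent\emph{The set $\mathcal O$.} By \eqref{mass}, $t^+$ pushes $\mu|_{\mathcal O}$ forward to $\nu|_{t^+(\mathcal O)}$, so the single valued theory applies. On $\{\sigma>0\}$ the cost is twisted in both variables, is nondegenerate, and satisfies the strong condition (A3s) of \cite{MTW05}; see \cite{KM10} and \cite[Section 1]{MS11}. For such a cost, with positive $C^{0,\alpha}$ densities and a target that is $c$-convex with respect to the source, the potential is $C^{2,\alpha}$ in the interior of the source \cite{LTW10} (see also \cite{MTW05,TW09}).

Given $x_0\in\mathcal O$, take as target a small geodesic ball $B$ around $t^+(x_0)$, and as source $s^+(B)$. By Proposition~\ref{prop:stay}, $\sigma>0$ near $(x_0,t^+(x_0))$. If $B$ is small, $\pi_x(B)$ is convex for all $x$ near $x_0$, which is the required $c$-convexity. So $u$ is $C^{2,\alpha}$ near $x_0$. By \eqref{jacobian} it solves $\det W=\sigma\rho/\bar\rho(t^+)>0$. Hence $u\in C^{k+2,\alpha}_{loc}(\mathcal O)$, and $t^+$ is a diffeomorphism there.

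This proves (i). For analytic data, the two elliptic equations above are analytic, and hence so are their smooth solutions \cite{Mor58}.

\medskip\noindent\emph{The free boundary.} Let $x_0\in S$ be a good point with $m(x_0)>0$, and center the coordinates at $(x_0,t^-(x_0))$. The proof of Lemma~\ref{lem:rescaled}(ii), applied at $\xi=0$, shows that $A_0:=D^2U(0)\in\A$ and $D^2V(0)=A_0^{-1}$. By \eqref{frozen}, $P(A_0)<b$. Case (b) of Proposition~\ref{prop:flat} gives $x_0\in\Int S$. So $m=0$ almost everywhere on $\partial S$, which completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) Let $\iota$ be the reflection in the equator, and let $\theta,\varphi\in[0,\pi]$ be the angles that $x,y$ make with $e_{n+1}$. By uniqueness, $u$ depends only on $\theta$, and we may normalize so that $v=u\circ\iota$. Partners then lie on a common meridian. The map $t^+$ acts by an increasing homeomorphism $\varphi=\tau(\theta)$, and $u'(\theta)=\sin(\tau(\theta)-\theta)$.

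Let $(x,y)\in\Gamma^-$ with $\theta<\pi/2$, so that $\varphi-\theta>\pi/2$. Then $(\iota y,\iota x)\in\Gamma$. Monotonicity of $\Gamma$ gives $\ip{x-\iota y}{y-\iota x}\ge0$, that is, $\ip w{\iota w}\le0$ for $w:=x-\iota y$. The chord $w$ is parallel to the meridian at the angle $(\theta+\pi-\varphi)/2<\pi/4$, so $\ip w{\iota w}=|w|^2\cos(\theta+\pi-\varphi)$. Hence $w=0$. It follows that $\varphi=\pi-\theta$, $\theta<\pi/4$ and $\tau(\theta)=3\theta$.

For large $\kappa$ the measures concentrate at opposite poles, so $\gamma^-$ charges $\{\theta<\pi/2\}$. Let $\theta_0\in(0,\pi/4)$ be the essential supremum of $\theta$ for this part of $\gamma^-$. Then $\tau=3\theta$ at $\theta_0$ and along a sequence increasing strictly to $\theta_0$. Put $f(\theta):=e^{\kappa\cos\theta}\sin^{n-1}\theta$ and $\bar f(\varphi):=f(\pi-\varphi)$. By \eqref{mass} and Lemma~\ref{lem:sole}, for $\theta$ slightly larger than $\theta_0$,
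\begin{equation}\label{ode}
\int_{\theta_0}^\theta f=\int_{3\theta_0}^{\tau(\theta)}\bar f .
\end{equation}
With $\zeta=\cos2\theta$, we compute
\[
\Xi(\theta):=\log\frac{f(\theta)}{3\bar f(3\theta)}=\kappa\zeta\sqrt{2+2\zeta}-(n-1)\log(1+2\zeta)-\log3 .
\]
For $\kappa>\sqrt2(n-1)$, this is strictly decreasing in $\theta\in(0,\pi/4)$.

If $\Xi(\theta_0)\le0$, then \eqref{ode} gives $\tau<3\theta$ just above $\theta_0$. The function $G(x,\iota x)=2u(\theta)+\cos2\theta$ vanishes at $\theta_0$, and it would have derivative $2\sin(\tau-\theta)-2\sin2\theta<0$ just above $\theta_0$. This contradicts $G\ge0$. So $\Xi(\theta_0)>0$, and the right derivative of $\tau$ at $\theta_0$ is $3e^{\Xi(\theta_0)}>3$. Since a sequence of left difference quotients equals $3$, $\tau$ is not differentiable at $\theta_0$.

(ii) Start from the solution in (i). By Theorem~\ref{thm:main} there are balls $B\Subset B'\Subset\Int S$ with $m>0$ on $B'$. Choose a smooth $\phi\ge0$ with $\{\phi>0\}=B\setminus Z$. Choose a smooth $\chi:\Sn\to[0,1]$ that equals $1$ outside a compact subset of $B'$ and satisfies $B\cap\{\chi>0\}=\Int Z$. For small $\eps>0$ let
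\[
\tilde u:=u+\eps\phi,\qquad\tilde v(y):=\max_x(\ip xy-\tilde u(x)),\qquad\tilde t:=Y^+(\cdot,\nabla\tilde u).
\]
Then $\tilde t$ equals $t^+$ outside $B$ and is a smooth diffeomorphism of $B'$ onto $t^+(B')$. For $y\notin t^+(B)$ we have $\tilde v(y)=v(y)$. For $y\in t^+(B)$, Lemma~\ref{lem:sole} shows that the maximum is attained only at the nondegenerate critical point $\tilde t^{-1}(y)$. So the new contact set is the union of the graph of $\tilde t$ and the graph of $t^-$ over $S\setminus\{\phi>0\}$.

Let $\tilde\gamma$ be the sum of $\chi(x)\gamma^-$ and the measure on the graph of $\tilde t$ that has the same second marginal as $\gamma-\gamma^-$. It lives on the new contact set, so it is optimal between its marginals. These agree with $\mu$ and $\nu$ outside compact subsets of $B'$ and $t^-(B')$. On $B'$ the first has density $\bar\rho(\tilde t)J\tilde t+\chi m$. On $t^-(B')$ the second has density $\rho(s^+)Js^++(\chi m)(s^-)Js^-$. Both are smooth and positive. After normalizing the total mass, they are the required densities.
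\end{proof}

\end{document}
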